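# Irrational and transcendental diagonal F-thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that diagonal $F$-thresholds need not be rational, or even algebraic. In every positive characteristic we construct standard graded, strongly $F$-regular hypersurfaces whose diagonal $F$-thresholds are algebraic of arbitrarily large degree. Allowing quasi-homogeneous equations, we obtain every real algebraic number modulo the integers, as well as transcendental numbers. The main ingredient is an exact description of certain quotients by Frobenius powers through the cohomology of line bundles on abelian varieties. The transcendental examples also use a polynomial that reads the digits of an exponent.

## 1. Introduction

In characteristic zero, log canonical thresholds on smooth varieties are rational because they can be read off a resolution of singularities. Their counterparts in characteristic $p>0$ are the $F$-thresholds, introduced in [MTW] and [HMTW] and shown to exist in every Noetherian ring in [DSNP]. These are defined as limits, so their rationality is not evident. It holds for polynomial rings [BMS], and it has been verified in several singular settings, including binomial hypersurfaces [MOY], Hibi rings [CM], and two-dimensional standard graded rings [TW]. Recently Betti, Raicu, Romeo and Singh [BRRS] computed the diagonal $F$-thresholds of determinants and Pfaffians, which are again rational. To our knowledge, it has remained open whether an $F$-threshold can be irrational. We settle this question, and show that rationality fails even for strongly $F$-regular hypersurfaces.

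Let $\mathbf k$ be a perfect field of characteristic $p>0$, for instance $\mathbb F_p$. Let $R$ be a positively graded $\mathbf k$-algebra of finite type, with maximal homogeneous ideal $\mathfrak m$. For $q=p^s$ put
$$v_R(q)=\max\{d:\mathfrak m^d\not\subseteq\mathfrak m^{[q]}\}.$$
The **diagonal $F$-threshold** of $R$ is $c(R)=\lim_{q\to\infty}v_R(q)/q$. A polynomial is **quasi-homogeneous** if it is homogeneous for some choice of positive degrees of the variables.

**Main Theorem.** *For each of the following numbers $\theta$ there is a strongly $F$-regular hypersurface ring $R=\mathbf k[x_1,\dots,x_N]/\langle G\rangle$ such that $c(R)-\theta$ is an integer.*

1. *$\theta=-\frac1g\cos^2\frac{\pi}{2g}$, for any odd $g\ge3$. Here $G$ is homogeneous.*
2. *$\theta$ is any real algebraic number. Here $G$ is quasi-homogeneous.*
3. *$\theta=\sum_{j\ge0}b^{-2^j}$, for any power $b\ge17$ of $p$. Here $G$ is quasi-homogeneous.*

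The number in (1) has degree $\varphi(g)/2$ over $\mathbb Q$, and the number in (3) is transcendental by a theorem of Kempner [Ke]. By contrast, the $F$-jumping numbers of these rings are all rational [BSTZ]. The closest negative result that we know is Trivedi's theorem that $F$-thresholds need not form a discrete set [Tr]. For Hilbert–Kunz multiplicities, irrational values were found by Brenner [Br], and transcendental ones appear in [THK]. A multiplicity measures the total length of $R/\mathfrak m^{[q]}$, whereas a threshold asks whether individual pieces vanish, and we do not use those results.

Our starting point is the method of [BRRS]. They realize $(R/\mathfrak m^{[q]})_d$ as the zeroth hypercohomology of a non-exact Koszul complex on $q$-th powers whose terms have no higher cohomology. They then analyze its homology sheaves on projective space. We place the same complex on an abelian variety, arranged so that a single homology sheaf survives in each multidegree. The use of abelian varieties as a source of irrational asymptotic invariants goes back to Cutkosky [Cu].

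Fix an elliptic curve $(E,o)$ over $\mathbf k$ and let $A=E^g$, with product principal polarization $H$. Let $\ell_1,\dots,\ell_m\in\mathbb Z^g$ be nonzero row vectors, viewed as homomorphisms $A\to E$. Put $D_j=\ell_j^*\mathcal O_E(2o)$, and write $D^t=\bigotimes_jD_j^{t_j}$ for $t\in\mathbb Z^m$. A basis of $H^0(\mathcal O_E(2o))$ pulls back to two sections $x_{j0},x_{j1}$ of $D_j$ without common zeros. Thus
$$M=\bigoplus_{n\in\mathbb N^m}H^0(A,H\otimes D^n)$$
is a multigraded module over the polynomial ring $S=\mathbf k[x_{j0},x_{j1}:1\le j\le m]$. Finally, set
$$\mathsf Q(t)=\mathrm{Id}+2\sum_jt_j\,\ell_j^{T}\ell_j.$$

**Frobenius Powers on Abelian Varieties.** *Let $n\in\mathbb N^m$ and $q=p^s$, $s\geq 0$. If some $n_j\ge2q$, then $(M/\mathfrak m^{[q]}M)_n=0$. Otherwise let $J=\{j:n_j\ge q\}$, and put $t_j=n_j-2q$ for $j\in J$ and $t_j=n_j$ for $j\notin J$. Then*
$$(M/\mathfrak m^{[q]}M)_n\simeq H^{|J|}(A,H\otimes D^t).\tag{1.1}$$
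*This group is nonzero if and only if $\mathsf Q(t)$ has exactly $|J|$ negative eigenvalues.*

**Example 1.1.** Take $g=1$ and $\ell_1=\ell_2=1$. The annihilator of $M$ is generated by the determinant $x_{10}x_{21}-x_{11}x_{20}$. If $J=\emptyset$ then $n_1+n_2\le2q-2$. If $|J|=1$, nonvanishing means $t_1+t_2<0$, that is, $n_1+n_2\le 2q-1$. If $|J|=2$, the group vanishes. By Corollary 3.1 below, this recovers the threshold $2$ of the generic $2\times2$ determinant.

For larger $g$, finding the top nonzero degree becomes a semidefinite program, and this gives case (1). For $g=2$ the eigenvalue condition lets us impose equations of the form $Y=X^2$ on normalized degrees, which gives case (2). For case (3) we combine one such equation with a Cantor set of exponents. Fractal regions of this kind are familiar from mixed test ideals [Pe]. In every case, a general reduction turns the resulting ring into a strongly $F$-regular hypersurface.

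Our hypersurfaces have very many variables, and their singularities are not isolated. We do not know whether a *standard* graded ring can have a transcendental diagonal $F$-threshold.

**Organization.** Section 2 contains background on duality, supports, abelian varieties and Jordan decompositions. Section 3 proves (1.1), and Section 4 carries out the reduction to hypersurfaces. Case (1) of the Main Theorem is proved in Section 5, and cases (2) and (3) in Section 6.

## 2. Preliminaries

The letter $q$ always denotes a power of $p$. For a vector $a$, we write $|a|$ for the sum of its entries and $\|a\|$ for its supremum norm. Inequalities between vectors are componentwise, and $\mathbf 1=(1,\dots,1)$.

### 2.1. Weighted thresholds and duality [BRRS]

Let $S=\mathbf k[y_1,\dots,y_r]$, and give $y_i$ a positive integer **weight** $w_i$. The ring $\overline S=S/\mathfrak m^{[q]}$ has a basis of monomials. For an ideal $I\subseteq\mathfrak m$, not necessarily homogeneous for $w$, put
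$$v_q(I,w)=\max\{w\cdot a:y^a\notin I+\mathfrak m^{[q]}\}.$$
Thus $v_q(I,\mathbf 1)=v_{S/I}(q)$. Let $\delta_q(I,w)$ be the least weight of a monomial occurring in an element of $(0:_{\overline S}I)$.

Taking the coefficient of $y^{(q-1)\mathbf 1}$ in a product defines a perfect pairing on $\overline S$. Under this pairing, $I\overline S$ is the orthogonal complement of $(0:_{\overline S}I)$. Hence $y^a\notin I\overline S$ exactly when $y^{(q-1)\mathbf 1-a}$ occurs in an element of $(0:_{\overline S}I)$. This gives a weighted form of the duality in [BRRS, §2.1]:
$$v_q(I,w)+\delta_q(I,w)=(q-1)|w|.\tag{2.1}$$

### 2.2. Dependence on the support

**Lemma 2.1.** *Let $M,N$ be finitely generated $\mathbb Z^m$-graded modules over a multigraded polynomial ring $S$, with $\operatorname{Supp}N\subseteq\operatorname{Supp}M$. There is a constant $C$ with the following property. For every homogeneous ideal $\mathfrak b$ and every $n$ with $(N/\mathfrak bN)_n\ne0$, we have $(M/\mathfrak bM)_{n'}\ne0$ for some $n'$ with $\|n-n'\|\le C$.*

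*Proof.* Fix $M$. The conclusion holds for every shift of $M$. Given an exact sequence $N'\to N\to N''\to0$, it passes from $N'$ and $N''$ to $N$. By prime filtrations and Noetherian induction, we may therefore assume that $N=S/\mathfrak p$ for a homogeneous prime $\mathfrak p\in\operatorname{Supp}M$, and that the conclusion holds for modules whose support is strictly contained in that of $N$.

Since $M_{\mathfrak p}\ne0$, there is a nonzero homogeneous map from a shift of $M$ to $S/\mathfrak p$. Its cokernel has strictly smaller support, which completes the induction. ∎

### 2.3. Line bundles on abelian varieties [Mu]

We use the index theorem [Mu, §16]. If $L$ is a line bundle on $A$ with $\chi(L)\ne0$, then exactly one group $H^i(A,L)$ is nonzero. The index $i$ is the number of positive roots, counted with multiplicity, of the polynomial $k\mapsto\chi(H^k\otimes L)$.

Identify $A$ with its dual by means of $H$. The homomorphism attached to $L=H\otimes D^t$ is then given by the integer matrix $\mathsf Q(t)$, so $\chi(H^k\otimes L)=\det(k\,\mathrm{Id}+\mathsf Q(t))$. Since $\mathsf Q(t)\equiv\mathrm{Id}\pmod 2$, its determinant is never zero. Consequently
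$$H^i(A,H\otimes D^t)\ne0\iff\mathsf Q(t)\text{ has exactly }i\text{ negative eigenvalues}.\tag{2.2}$$

### 2.4. Strings [HM]

Let $T$ have degree $w\ge1$. A finite-dimensional graded module $X$ over $\mathbf k[T]/(T^q)$ is a direct sum of graded cyclic modules, which we call **strings**. A string is free when its length is $q$. Let $\sigma(X)$ be the least degree in which a nonfree string starts, with $\sigma(X)=\infty$ if $X$ is free.

As in [HM], let $T$ act on a tensor product by $T\otimes1+1\otimes T$. The tensor product of a free string with any string is free, so
$$\sigma(X\otimes Y)\ge\sigma(X)+\sigma(Y).\tag{2.3}$$

The basic example is $\mathbf k[z_1,\dots,z_w]/\mathfrak m^{[q]}$, with $T=z_1\cdots z_w$. Its strings are generated by the monomials $z^a$ with $\min_ia_i=0$. The string generated by $z^a$ has length $l=q-\max_ia_i$, so
$$|a|\ge q-l.\tag{2.4}$$

**Lemma 2.2.** *Let $T$ act on $\mathbf k[z_{ij}]/\mathfrak m^{[q]}$ as multiplication by*
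$$h_{w,L}=\sum_{i=1}^{2L}z_{i1}\cdots z_{iw}.$$
*Then every nonfree string starts in degree at least $Lq$.*

*Proof.* By (2.3) we may assume that $L=1$. By (2.4), the module is a direct sum of modules $Y=\mathbf k[T_1,T_2]/(T_1^l,T_2^{l'})$ with $T=T_1+T_2$. Each of these is generated in degree at least $2q-l-l'$.

The quotient $Y/TY$ is spanned by the powers $T_1^j$. For $j<l+l'-q$, the element $T^{q-1}T_1^j$ contains the nonzero term $\pm T_1^{q-l'+j}T_2^{l'-1}$. Hence the string starting in the degree of $T_1^j$ is free. Every nonfree string therefore starts in degree at least
$$2q-l-l'+w\max(0,\,l+l'-q)\ge q.\qquad∎$$

## 3. Frobenius powers and cohomology

In this section we prove the cohomological formula from the Introduction and transfer it from the module $M$ to a ring.

*Proof of (1.1).* Since $x_{j0}^q$ and $x_{j1}^q$ have no common zeros, the Koszul complex
$$0\to D_j^{n_j-2q}\to\big(D_j^{n_j-q}\big)^{\oplus2}\to D_j^{n_j}\to0$$
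is exact. Place its last term in cohomological degree zero, and let $\mathcal K_j^\bullet$ be obtained by deleting the terms with negative exponent. Then $\mathcal K_j^\bullet$ is quasi-isomorphic to
$$\begin{cases}D_j^{n_j}&\text{if }0\le n_j<q,\\ D_j^{n_j-2q}[1]&\text{if }q\le n_j<2q,\\ 0&\text{if }n_j\ge2q.\end{cases}$$

Put $\mathcal K^\bullet=H\otimes\bigotimes_j\mathcal K_j^\bullet$. Its terms are sums of line bundles $H\otimes D^{n'}$ with $n'\ge0$, and these have no higher cohomology by (2.2). The complex of global sections of $\mathcal K^\bullet$ is the degree $n$ part of the Koszul complex of $M$ on the elements $x_{j0}^q,x_{j1}^q$. Therefore
$$\mathbb H^0(A,\mathcal K^\bullet)=(M/\mathfrak m^{[q]}M)_n.$$

If some $n_j\ge2q$, then $\mathcal K^\bullet$ is exact. Otherwise it is quasi-isomorphic to $(H\otimes D^t)[|J|]$. This proves (1.1), and (2.2) gives the nonvanishing criterion. ∎

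Taking $q=1$ shows that $M/\mathfrak mM$ is finite-dimensional, so $M$ is finitely generated over $S$. Let $R_\ell$ be the image of $S$ in the domain $\bigoplus_nH^0(A,D^n)$. Then $M$ is a faithful $R_\ell$-module, so $M$ and $R_\ell$ have the same support. For a multigraded $S$-module $N$, write
$$\Sigma_q(N)=\{n:(N/\mathfrak m^{[q]}N)_n\ne0\}.$$

**Corollary 3.1.** *Every point of either of the sets $\Sigma_q(R_\ell)$ and $\Sigma_q(M)$ lies within a bounded distance of the other set, with a bound independent of $q$. Moreover, if $n\in\Sigma_q(R_\ell)$ and $0\le n'\le n$, then $n'\in\Sigma_q(R_\ell)$.*

*Proof.* The first statement is Lemma 2.1, applied in both directions. The second holds because $(R_\ell)_n=(R_\ell)_{n'}(R_\ell)_{n-n'}$. ∎

## 4. Reduction to hypersurfaces

We now show that the weighted thresholds of Section 2.1 are, up to an integer, diagonal $F$-thresholds of strongly $F$-regular hypersurfaces.

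**Theorem 4.1.** *Let $S$ be a polynomial ring with weights $w$, and let $0\ne I\subseteq\mathfrak m$ be homogeneous for some positive grading of the variables. Let $b>1$ be a power of $p$. Suppose that, as $q$ ranges over the powers of $b$,*
$$v_q(I,w)\le\theta q+C\quad\text{for a constant }C\ge0,\qquad\text{and}\qquad v_q(I,w)/q\to\theta.$$
*Then there is a strongly $F$-regular hypersurface ring $R$, defined by a quasi-homogeneous polynomial $G$, with $c(R)-\theta\in\mathbb Z$. If $I$ is homogeneous for $w$, then $G$ can be taken homogeneous.*

The proof has three steps: we pass to a single equation, remove the weights, and check $F$-regularity. Adding variables to embed a pathology in an $F$-regular hypersurface is in the spirit of Singh and Swanson [SS].

Throughout this section, $q\geq b$ is a power of $b$. Put $\delta=|w|-\theta$ and $C'=C+|w|$. By (2.1),
$$\delta_q(I,w)\ge\delta q-C',\qquad\delta_q(I,w)/q\to\delta.\tag{4.1}$$

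### 4.1. A single equation

Choose homogeneous generators $f_1,\dots,f_m$ of $I$ and an integer $K\ge1+bC'$. Adjoin variables $u_1,\dots,u_m$ of weight at least $K$, and variables $z_1,\dots,z_D$ of weight one, where $D\ge K$. Call the new ring $S'$ and its weights $w'$. Set
$$F_0=\sum_ku_kf_k,\qquad h=z_1\cdots z_D,\qquad F=F_0+h.$$
If $I$ is homogeneous for $w$, take the $f_k$ homogeneous for $w$, take $D$ large, and give $u_k$ the weight $D-w(f_k)$. Then $F$ is homogeneous for $w'$.

**Lemma 4.2.** *We have $\delta_q(\langle F\rangle,w')/q\to\delta+1$.*

*Proof.* If $\gamma\in\overline S$ annihilates $I$, then $z_1^{q-1}\gamma$ annihilates $F$. Hence $\delta_q(\langle F\rangle,w')\le\delta_q(I,w)+q-1$.

For the lower bound, decompose $\mathbf k[z]/\mathfrak m^{[q]}$ into the strings of $h$ described in Section 2.4. Multiplication by $F$ respects this decomposition. It is therefore enough to consider an annihilator of $F$ of the form
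$$z^a\sum_{i=0}^{l-1}\gamma_ih^i,\qquad\gamma_i\in S[u]/\mathfrak m^{[q]},$$
where $z^a$ generates a string of length $l$. Annihilating $F$ means that $F_0\gamma_0=0$ and $F_0\gamma_i=-\gamma_{i-1}$ for $0<i<l$. Hence
$$\gamma_i=\pm F_0^{\,l-1-i}\gamma_{l-1},\qquad F_0^{\,i+1}\gamma_i=0.$$

Consider a monomial of this annihilator. It comes from a component $\gamma$ of some $\gamma_i$ that is homogeneous of some degree $j$ in the $u$-variables. We have $j\ge l-1-i$ and $F_0^{\,i+1}\gamma=0$. Put $r=i+j$, so that $l\le r+1$. By (2.4), the $u$- and $z$-variables contribute to the weight of our monomial at least
$$q-l+Di+Kj\ \ge\ q-1+(K-1)r.\tag{4.2}$$

Let $q'$ be the least power of $b$ exceeding $r$. If $q'\ge q$, then $r\ge q/b$. In this case $(K-1)r\ge|w|q\ge\delta q$, so (4.2) is already at least $(\delta+1)q-1$.

Suppose now that $q'<q$. Since $q'\ge i+1$, we have
$$0=F_0^{q'}\gamma=\sum_ku_k^{q'}f_k^{q'}\gamma.$$
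Because $j<q'$, different summands involve different $u$-monomials. All exponents of these monomials are less than $2q'\le q$. So every coefficient of $\gamma$, as a polynomial in the $u$-variables, annihilates $I^{[q']}$ in $\overline S$. Flatness of Frobenius on $S$ gives
$$(\mathfrak m^{[q]}:I^{[q']})=(\mathfrak m^{[q/q']}:I)^{[q']}.$$
By (4.1), the variables of $S$ therefore contribute a weight of at least
$$q'\,\delta_{q/q'}(I,w)\ \ge\ \delta q-C'q'\ \ge\ \delta q-bC'(r+1).$$
Adding this to (4.2) and using $K-1\ge bC'$ gives a total weight of at least $(\delta+1)q-1-bC'$. ∎

### 4.2. Removing the weights

Let $L=|w'|$. For each variable of $S'$ of weight $k>1$, substitute a copy of the form $h_{k,L}$ of Lemma 2.2, using new variables each time. Leave the variables of weight one unchanged. This turns $F$ into a polynomial
$$G=G_0+z_1\cdots z_D$$
in a polynomial ring $S''$, with $N$ variables say. Here $G_0\ne0$ does not involve $z_1,\dots,z_D$.

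Give $S''$ the standard grading. Tensoring the string decompositions from Lemma 2.2 writes $\overline{S''}$ as a direct sum of graded $\overline{S'}$-submodules of two kinds:

- free cyclic modules, one of which is generated in degree zero;
- modules concentrated in degrees at least $Lq$.

The annihilator of $G$ is the direct sum of the annihilators of $F$ in these summands. On a free summand generated in degree $d$, degree corresponds to $w'$-weight plus $d$. Since $\delta_q(\langle F\rangle,w')<Lq$, we obtain
$$\delta_q(\langle G\rangle,\mathbf 1)=\delta_q(\langle F\rangle,w').$$
Let $R=S''/\langle G\rangle$. The limit defining $c(R)$ exists [DSNP], so it may be computed along the powers of $b$. By (2.1) and Lemma 4.2,
$$c(R)=N-\delta-1=\theta+(N-|w|-1).$$

If $F$ is homogeneous for $w'$, then $G$ is homogeneous. In general, the grading for which $I$ is homogeneous extends to a positive rational grading of $S'$ making $F$ homogeneous. When a variable of degree $d$ is replaced by $h_{k,L}$, give the new variables degree $d/k$. After clearing denominators, this shows that $G$ is quasi-homogeneous.

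### 4.3. Strong F-regularity

The polynomial $G$ is linear in $z_1$ with coprime coefficients, so it is irreducible. The localization $R_h$ is regular, since $\partial G/\partial z_1$ is a unit there. By Glassbrenner's criterion [Gl], $R$ is then strongly $F$-regular provided that $hG^{q-1}\notin\mathfrak m^{[q]}$ for some $q$.

The part of $hG^{q-1}$ of degree $D(q-1)$ in $z_1,\dots,z_D$ is $-h^{q-1}G_0$. For large $q$ it lies outside $\mathfrak m^{[q]}$. This completes the proof of Theorem 4.1. ∎

## 5. Homogeneous examples

Case (1) of the Main Theorem will follow from an explicit computation for a standard graded domain. Let $g\ge3$ be odd, and let $X_i$, for $i\in\mathbb Z/g$, be the coordinate forms on $\mathbb Z^g$.

**Theorem 5.1.** *Let $R_\ell$ be the ring attached to the $2g$ forms $2gX_i$ and $X_i-X_{i+1}$. It is a standard graded domain on $4g$ generators, and*
$$v_{R_\ell}(q)=\Big(3g-\frac1g\cos^2\frac{\pi}{2g}\Big)q+O(1).$$
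*In particular, $c(R_\ell)=15-(5+\sqrt5)/40$ when $g=5$.*

The optimization below is the eigenvalue bound of Delorme and Poljak [DP] for the maximum cut of an odd cycle.

*Proof.* The form $\sum_i(X_i-X_{i+1})^2$ has largest eigenvalue
$$\lambda=2+2\cos(\pi/g)=4\cos^2(\pi/2g).$$
Put $\theta=3g-\lambda/4g$, and note that $\theta>3g-1$. By Corollary 3.1, it suffices to show that $\max\{|n|:n\in\Sigma_q(M)\}=\theta q+O(1)$. We write $t_i$ for the entries of $t$ attached to the forms $2gX_i$, and $t_i'$ for those attached to $X_i-X_{i+1}$.

*The upper bound.* Let $n\in\Sigma_q(M)$. Then $|J|\le g$, since $\mathsf Q(t)$ is a $g\times g$ matrix. If $|J|\le g-1$, then
$$|n|\le(2g+|J|)q\le(3g-1)q<\theta q.$$
If $|J|=g$, then $\mathsf Q(t)$ is negative definite, and so is $\mathsf Q(t)-\mathrm{Id}$. Evaluate the associated Hermitian form on the vector $(\omega^i)_i$, where $\omega=\exp(\pi\sqrt{-1}\,(g-1)/g)$ is a $g$-th root of unity. Since $|1-\omega|^2=\lambda$, we get
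$$4g^2\sum_it_i+\lambda\sum_it_i'\le0.$$
As $t_i'<q$ for all $i$, it follows that
$$|n|=2gq+\sum_it_i+\sum_it_i'\le2gq+\Big(1-\frac{\lambda}{4g^2}\Big)\sum_it'_i\le\theta q.$$

*The lower bound.* Let $r=\lceil\lambda q/4g^2\rceil+1$, which is at most $q$ when $q$ is large. Take $n_i=2q-r$ for the forms $2gX_i$, and $n_i'=q-1$ for the others. Then $|J|=g$, and the largest eigenvalue of $\mathsf Q(t)$ is
$$1-8g^2r+2(q-1)\lambda<0.$$
Hence $n\in\Sigma_q(M)$, and $|n|=\theta q+O(1)$. ∎

Applying Theorem 4.1 to the ideal defining $R_\ell$, with $w=\mathbf 1$ and $b=p$, proves case (1) of the Main Theorem.

## 6. Quasi-homogeneous examples

To prove cases (2) and (3), we build a ring in which an element of maximal weight must approximately solve a prescribed system of equations. The unknown lies in the simplex
$$\mathcal S=\{z\in\mathbb R^d_{\ge0}:|z|=1\},$$
whose vertices we denote by $\mathbf e_i$. Every affine function on $\mathcal S$ extends uniquely to a linear form on $\mathbb R^d$. We call a function $\Phi$ on $\mathcal S$ **parabolic** if $\Phi=Y-X^2$ for linear forms $X,Y$ with rational coefficients.

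### 6.1. Imposing a parabolic equation

Let $P=R_\ell$ be the ring attached to $g=2$ and the three forms $X_1$, $X_2$, $X_1+X_2$. It is graded by $\mathbb N^3$.

**Lemma 6.1.** *For every parabolic $\Phi$ there are linear maps $\tau^-,\tau^+:\mathbb R^d\to\mathbb R^3$ with positive rational coefficients, and a number $0<\varepsilon_0<1$, with the following properties.*

(a) *Let $z\ge0$, and suppose that $\varepsilon=1-|z|$ lies in $[1/q,\varepsilon_0]$. Suppose that for both signs we have $q\tau^\pm(z)\in\mathbb N^3$ and $q\tau^\pm(z)+\nu^\pm\in\Sigma_q(P)$, where $\nu^\pm\in\mathbb N^3$. Then*
$$\Phi(z/|z|)=O(\varepsilon)\qquad\text{and}\qquad|\nu^\pm|=O(\varepsilon q).$$

(b) *Suppose that $z^*\in\mathcal S$ and $\Phi(z^*)=0$. For each small $\varepsilon>0$ and all large $q$, every $n\in\mathbb N^3$ with $n\le(1-\varepsilon)q\tau^\pm(z^*)$ lies in $\Sigma_q(P)$.*

*Proof.* The matrix $\sum_js_j\ell_j^T\ell_j$ has determinant
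$$\Delta(s)=(s_1+s_3)(s_2+s_3)-s_3^2.$$
Let $s^0=(\frac12,-\frac14,\frac12)$ and $\mathcal U=\{s:\|s-s^0\|\le\frac1{16}\}$. All three partial derivatives of $\Delta$ are at least $\frac18$ on $\mathcal U$. For $s\in\mathcal U$, the criterion following (1.1) specializes as follows.

- If $n=q\big(s+(0,2,0)\big)$ is integral, then $J=\{2\}$ and $t=qs$. So $n\in\Sigma_q(M)$ if and only if $\det\mathsf Q(t)<0$.
- If $n=q\big((2,0,2)-s\big)$ is integral, then $J=\{1,3\}$ and $t=-qs$. The first diagonal entry of $\mathsf Q(t)$ is negative, so $n\in\Sigma_q(M)$ if and only if $\det\mathsf Q(t)>0$.

In both cases $\det\mathsf Q(t)=4q^2\big(\Delta(s)+O(1/q)\big)$.

For a small rational $\eta>0$, define on $\mathcal S$
$$x=\tfrac12+\eta X,\qquad y=\tfrac14+\eta X+\eta^2Y,\qquad s(z)=(1-x,\ y-x,\ x).$$
Then $\Delta(s(z))=y-x^2=\eta^2\Phi(z)$. Choose $\eta$ so that $\|s(z)-s^0\|\le\frac1{32}$ on $\mathcal S$. Let $\tau^\pm$ be the linear maps given on $\mathcal S$ by
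$$\tau^-(z)=s(z)+(0,2,0),\qquad\tau^+(z)=(2,0,2)-s(z).$$

(a) Put $z'=z/|z|$. Choose $\mu^\pm\le\nu^\pm$ in $\mathbb N^3$ with $|\mu^\pm|=\min(|\nu^\pm|,\lfloor q/64\rfloor)$. By Corollary 3.1 and the inequality $1/q\le\varepsilon$, the set $\Sigma_q(M)$ contains points of the form
$$q\big(\tau^\pm(z')+\mu^\pm/q+O(\varepsilon)\big).$$
The corresponding values of $s$ are $s(z')\mp\mu^\pm/q+O(\varepsilon)$, and they lie in $\mathcal U$ if $\varepsilon_0$ is small. The two criteria above give
$$\eta^2\Phi(z')+\frac{|\mu^-|}{8q}\le O(\varepsilon),\qquad-\eta^2\Phi(z')+\frac{|\mu^+|}{8q}\le O(\varepsilon).$$
Thus $\Phi(z')=O(\varepsilon)$ and $|\mu^\pm|=O(\varepsilon q)$. For small $\varepsilon_0$, the latter bound forces $\mu^\pm=\nu^\pm$.

(b) Choose a lattice point nearest to $(1-\varepsilon/2)q\tau^\pm(z^*)$. Its value of $s$ is
$$s(z^*)\pm\tfrac\varepsilon2\tau^\pm(z^*)+O(1/q).$$
We have $\Delta(s(z^*))=0$, and $\Delta$ is strictly increasing in each variable on $\mathcal U$. So this lattice point lies in $\Sigma_q(M)$ for large $q$. Both parts of Corollary 3.1 now give the claim. ∎

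### 6.2. Reading digits

Call a closed set $\mathcal C\subseteq\mathcal S$ **readable** if there exist forms $\phi_1,\dots,\phi_d$ of positive degree in a polynomial ring $\mathbf k[u]$, a positive integer $B$, and a power $b>1$ of $p$, with the two properties below. In them, $q$ is a power of $b$, $a\in\mathbb N^d$, $\phi^a=\prod_i\phi_i^{a_i}$, and $z=Ba/q$.

- **(R1)** If $\phi^a\mathfrak m^e\not\subseteq\mathfrak m^{[q]}$, then $\varepsilon=1-|z|$ satisfies $\varepsilon\ge1/q$, $e=O(\varepsilon q)$, and $\operatorname{dist}(z,\mathcal C)=O(\varepsilon)$.
- **(R2)** Let $\zeta\in\mathcal C$ have positive entries, and let $\varepsilon>0$. For all large $q$, the inequality $z\le(1-\varepsilon)\zeta$ implies $\phi^a\notin\mathfrak m^{[q]}$.

Replacing the $\phi_i$ by their $k$-th powers multiplies $B$ by $k$. The simplex itself is readable: take one variable $u$, all $\phi_i=u$, $B=1$ and $b=p$.

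For a second example, let $d=3$, let $b\ge17$ be a power of $p$, and set
$$\mathbf d_0=(0,0,b-1),\qquad\mathbf d_1=(1,1,b-3),\qquad\mathbf d_2=(0,2,b-3).$$

**Lemma 6.2.** *The Cantor set $\mathcal C_b=\big\{\sum_{j\ge1}b^{-j}\mathbf d_{r_j}:r_j\in\{0,1,2\}\big\}\subseteq\mathcal S$ is readable.*

*Proof.* In $\mathbf k[u_1,u_2,u_3]$ put
$$f=\sum_{r=0}^2u^{(b-1)\mathbf 1-\mathbf d_r},\qquad\phi_i=fu_i^{b-1},\qquad B=b-1.$$
Then $\phi^a=f^{|a|}u^{qz}$, which has degree $3q|z|$. Write $q=b^s$. Since $b$ is a power of $p$, for $0\le j\le s$ we have
$$\prod_{i=j}^{s-1}f^{b^i}=\sum_{r_j,\dots,r_{s-1}}u^{(q-b^j)\mathbf 1-\sum_ib^i\mathbf d_{r_i}}.\tag{6.1}$$
The monomials on the right are distinct, by uniqueness of expansions in base $b$.

For (R1), comparing degrees gives $3q|z|+e\le3(q-1)$. Hence $\varepsilon\ge1/q$ and $e\le3\varepsilon q$. Let $j\ge0$ be minimal with $b^j\ge\varepsilon q$, so that $j\le s$ and $b^j<b\varepsilon q$. Then
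$$|a|=\frac{(1-\varepsilon)q}{b-1}\ge b^j+\dots+b^{s-1},$$
so the product (6.1) divides $f^{|a|}$. Some monomial of (6.1), multiplied by $u^{qz}$, therefore lies outside $\mathfrak m^{[q]}$. This means that
$$qz\le(b^j-1)\mathbf 1+\sum_{i=j}^{s-1}b^i\mathbf d_{r_i}$$
for some digits $r_i$. Hence $z\le\zeta+b\varepsilon\mathbf 1$ for some $\zeta\in\mathcal C_b$. Since $|\zeta|=1$ and $|z|=1-\varepsilon$, we conclude that $\|z-\zeta\|=O(\varepsilon)$.

For (R2), let $\zeta=\sum_jb^{-j}\mathbf d_{r_j}$ and $c=\sum_{j=1}^sb^{s-j}\mathbf d_{r_j}$. By (6.1) with $j=0$, the polynomial $f^{(q-1)/(b-1)}u^c$ contains the monomial $u^{(q-1)\mathbf 1}$, so it is not in $\mathfrak m^{[q]}$. We have $\|q\zeta-c\|\le1$. Thus, for large $q$, the inequality $z\le(1-\varepsilon)\zeta$ implies $qz\le c$, and then $\phi^a$ divides this polynomial. ∎

### 6.3. From equations to thresholds

**Theorem 6.3.** *Let $\mathcal C\subseteq\mathcal S$ be readable, and let $\Phi_1,\dots,\Phi_m$ be parabolic. Suppose that $z^*\in\mathcal C$ has positive entries, is a common zero of the $\Phi_k$, and satisfies*
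$$\|\zeta-z^*\|=O\big(\max_k|\Phi_k(\zeta)|\big)\qquad\text{for }\zeta\in\mathcal C.\tag{6.2}$$
*Then for every rational linear form $\Lambda$ there is a strongly $F$-regular quasi-homogeneous hypersurface ring $R$ with $c(R)-\Lambda(z^*)\in\mathbb Z$.*

*Proof.* Let $\tau_k^\pm$ be attached to $\Phi_k$ by Lemma 6.1, with a common $\varepsilon_0$. Choose the data of Section 6.2 for $\mathcal C$ so that all $B\tau_k^\pm(\mathbf e_i)$ and $B\Lambda(\mathbf e_i)$ are integral. Consider the standard graded ring
$$\mathcal R=\mathbf k[u]\otimes\bigotimes_{k=1}^m(P\otimes P)$$
and the spaces of forms
$$V_i=\phi_i\otimes\bigotimes_{k=1}^m\big(P_{B\tau_k^-(\mathbf e_i)}\otimes P_{B\tau_k^+(\mathbf e_i)}\big)\subseteq\mathcal R.$$
For $a\in\mathbb N^d$ and $z=Ba/q$, the product $V^a=\prod_iV_i^{a_i}$ equals
$$V^a=\phi^a\otimes\bigotimes_{k=1}^m\big(P_{q\tau_k^-(z)}\otimes P_{q\tau_k^+(z)}\big).\tag{6.3}$$
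The ring $\mathcal R/\mathfrak m^{[q]}$ is the tensor product of the corresponding quotients of the factors. So a tensor product of subspaces survives in it exactly when each factor survives.

Let $K$ be a large integer, and put $W_i=B(K+\Lambda(\mathbf e_i))>0$. Present $\mathcal R=S/I$ using variables of weight one for a basis of $\mathcal R_1$, and further variables of weight $W_i$ for a basis of each $V_i$. The ideal $I$ is nonzero and is homogeneous for the grading induced from $\mathcal R$. Moreover,
$$v_q(I,w)=\max\{W\cdot a+e:V^a\mathfrak m^e\not\subseteq\mathfrak m^{[q]}\},\qquad W\cdot a=q\big(K|z|+\Lambda(z)\big).$$
We verify the hypotheses of Theorem 4.1 for $\theta=K+\Lambda(z^*)$. Below, $q$ is a power of $b$, and the implied constants do not depend on $K$.

*The upper bound.* Suppose that $V^a\mathfrak m^e\not\subseteq\mathfrak m^{[q]}$, and put $\varepsilon=1-|z|$. By (6.3), we can write
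$$e=e_0+\sum_k\big(|\nu_k^-|+|\nu_k^+|\big),$$
where $\phi^a\mathfrak m^{e_0}\not\subseteq\mathfrak m^{[q]}$ and $q\tau_k^\pm(z)+\nu_k^\pm\in\Sigma_q(P)$. By (R1), we have $\varepsilon\ge1/q$ and $e_0=O(\varepsilon q)$, and $z$ is within $O(\varepsilon)$ of some $\zeta\in\mathcal C$.

If $\varepsilon\le\varepsilon_0$, then Lemma 6.1(a) gives $e=O(\varepsilon q)$ and $\Phi_k(\zeta)=O(\varepsilon)$ for all $k$. By (6.2), it follows that $\|z-z^*\|=O(\varepsilon)$. Hence
$$W\cdot a+e\le\theta q-K\varepsilon q+O(\varepsilon q).$$
If $\varepsilon>\varepsilon_0$, the same inequality holds simply because $e=O(q)$ and $z$ is bounded. Taking $K$ large therefore gives $v_q(I,w)\le\theta q$ for all $q$.

*The lower bound.* Fix a small $\varepsilon>0$, and take $a_i=\lfloor(1-\varepsilon)qz_i^*/B\rfloor$. By (R2) and Lemma 6.1(b), every factor in (6.3) survives modulo $\mathfrak m^{[q]}$ when $q$ is large. Hence
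$$\liminf v_q(I,w)/q\ge(1-\varepsilon)\theta.$$
Letting $\varepsilon\to0$ shows that $v_q(I,w)/q\to\theta$, so Theorem 4.1 applies. ∎

### 6.4. Algebraic numbers

Let $\alpha$ be a real algebraic number with minimal polynomial $\pi(x)=\sum_{j=0}^r\pi_jx^j$. On $\mathbb R^{2r}$, with coordinates $x_1,\dots,x_{2r}$, consider the functions
$$\begin{aligned}\Phi_1&=\pi_0+\pi_1x_1+\dots+\pi_rx_r,\\ \Phi_{2k}&=x_{2k}-x_k^2&&(1\le k\le r),\\ \Phi_{2k+1}&=x_{2k}+2x_{2k+1}+x_{2k+2}-(x_k+x_{k+1})^2&&(1\le k<r).\end{aligned}$$
They all vanish at the point $(\alpha,\alpha^2,\dots,\alpha^{2r})$. Choose a simplex with rational vertices that contains this point in its interior, and on which $x_1$ takes no other root of $\pi$ as a value. Identify it with $\mathcal S$ by barycentric coordinates, and call our point $z^*$. Then the $\Phi_k$ are parabolic, and $z^*$ has positive entries.

Put $\rho=\max_k|\Phi_k|$. We have
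$$2(x_{2k+1}-x_kx_{k+1})=\Phi_{2k+1}-\Phi_{2k}-\Phi_{2k+2},$$
so induction on $j$ gives $x_j-x_1^j=O(\rho)$ on the simplex. Hence $\pi(x_1)=O(\rho)$. Since $\alpha$ is a simple root, this gives $x_1-\alpha=O(\rho)$, and (6.2) follows. Theorem 6.3, with $\mathcal C=\mathcal S$ and $\Lambda=x_1$, proves case (2) of the Main Theorem.

### 6.5. A transcendental number

Let $\kappa=\sum_{j\ge0}b^{-2^j}$. Then $\kappa^2=\sum_{k\ge1}r_kb^{-k}$, where $r_k$ counts the ordered pairs $(i,j)$ with $2^i+2^j=k$. We have $r_k=1$ exactly when $k\ge2$ is a power of two, and $r_k\in\{0,2\}$ otherwise. So the point $z^*=\sum_kb^{-k}\mathbf d_{r_k}\in\mathcal C_b$ has positive entries and satisfies
$$z_1^*=\kappa-b^{-1},\qquad z_2^*=\kappa^2.$$
It is therefore a zero of the parabolic function $\Phi=z_2-X^2$, where $X=z_1+|z|/b$.

It remains to check (6.2). Suppose that the digit sequences of $\zeta\in\mathcal C_b$ and $z^*$ first differ in position $j$. Then
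$$|\zeta_2-z_2^*|\ge b^{-j}\,\frac{b-3}{b-1},\qquad|\zeta_1-z_1^*|\le b^{-j}\,\frac{b}{b-1},$$
and so $|\zeta_1-z_1^*|\le2|\zeta_2-z_2^*|$. On $\mathcal C_b$ we have $0<X\le\frac1b+\frac1{b-1}<\frac18$. It follows that
$$|\Phi(\zeta)|=|\Phi(\zeta)-\Phi(z^*)|\ge|\zeta_2-z_2^*|-\tfrac14|\zeta_1-z_1^*|\ge\tfrac12|\zeta_2-z_2^*|.$$
Since $|\zeta|=|z^*|=1$, these estimates give $\|\zeta-z^*\|\le6|\Phi(\zeta)|$.

By Lemma 6.2, we may apply Theorem 6.3 with $\mathcal C=\mathcal C_b$ and $\Lambda=X$. It yields a strongly $F$-regular hypersurface $R$ with $c(R)-\kappa\in\mathbb Z$. This proves case (3) and completes the proof of the Main Theorem. ∎

## References

[BRRS] B. Betti, C. Raicu, F. Romeo, J. Singh, *Diagonal F-thresholds for determinants and Pfaffians*, arXiv:2602.05761.

[BMS] M. Blickle, M. Mustaţă, K. E. Smith, *Discreteness and rationality of F-thresholds*, Michigan Math. J. 57 (2008).

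[BSTZ] M. Blickle, K. Schwede, S. Takagi, W. Zhang, *Discreteness and rationality of F-jumping numbers on singular varieties*, Math. Ann. 347 (2010).

[Br] H. Brenner, *Irrational Hilbert–Kunz multiplicities*, arXiv:1305.5873.

[CM] T. Chiba, K. Matsuda, *Diagonal F-thresholds and F-pure thresholds of Hibi rings*, Comm. Algebra 43 (2015).

[Cu] S. D. Cutkosky, *Zariski decomposition of divisors on algebraic varieties*, Duke Math. J. 53 (1986).

[DP] C. Delorme, S. Poljak, *Laplacian eigenvalues and the maximum cut problem*, Math. Programming 62 (1993).

[DSNP] A. De Stefani, L. Núñez-Betancourt, F. Pérez, *On the existence of F-thresholds and related limits*, Trans. Amer. Math. Soc. 370 (2018).

[Gl] D. Glassbrenner, *Strong F-regularity in images of regular rings*, Proc. Amer. Math. Soc. 124 (1996).

[HM] C. Han, P. Monsky, *Some surprising Hilbert–Kunz functions*, Math. Z. 214 (1993).

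[HMTW] C. Huneke, M. Mustaţă, S. Takagi, K.-i. Watanabe, *F-thresholds, tight closure, integral closure, and multiplicity bounds*, Michigan Math. J. 57 (2008).

[Ke] A. J. Kempner, *On transcendental numbers*, Trans. Amer. Math. Soc. 17 (1916).

[MOY] K. Matsuda, M. Ohtani, K. Yoshida, *Diagonal F-thresholds on binomial hypersurfaces*, Comm. Algebra 38 (2010).

[MTW] M. Mustaţă, S. Takagi, K.-i. Watanabe, *F-thresholds and Bernstein–Sato polynomials*, European Congress of Mathematics, Eur. Math. Soc., 2005.

[Mu] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

[Pe] F. Pérez, *On the constancy regions for mixed test ideals*, J. Algebra 396 (2013).

[SS] A. K. Singh, I. Swanson, *Associated primes of local cohomology modules and of Frobenius powers*, Int. Math. Res. Not. (2004).

[THK] *Transcendental Hilbert–Kunz multiplicities*, arXiv:2607.28205.

[Tr] V. Trivedi, *Nondiscreteness of F-thresholds*, Math. Res. Lett. 27 (2020).

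[TW] V. Trivedi, K.-i. Watanabe, *Hilbert–Kunz density functions and F-thresholds*, J. Algebra 567 (2021).
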